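# The Lifetime of Quasiparticles in a Fermi Gas at Zero Temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a weakly interacting Fermi gas on a large three-dimensional torus, starting from finitely many particles and holes on top of a correlated Fermi ball. We control the Schrödinger evolution in norm up to any fixed multiple of the collision time. We prove that a quasiparticle decays exponentially at the golden rule rate, and that this rate vanishes quadratically at the Fermi surface, as predicted by Landau. The decay products converge to the branching process associated with the quantum Boltzmann equation.

## 1 Introduction

Landau's theory [Lan57] describes an interacting Fermi gas at zero temperature by particles and holes that move almost freely. It is consistent only because these excitations live long: a quasiparticle with energy $E$ above the Fermi level should decay exponentially, at a rate proportional to $E^2$. This law was obtained in formal perturbation theory in [Gal58, QF58, Lut61]. We are not aware of a derivation from the Schrödinger equation.

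Rigorous work on the correlated Fermi ball has mostly concerned its energy and its undamped motion. Bosonization gives the correlation energy in the mean-field regime [BNPSS21, CHN23]. Benedikter, Nam, Porta, Schlein and Seiringer [BNPSS22] used it to approximate the evolution of pair excitations in norm by a quasifree evolution, in which excitations do not decay. Cárdenas and Chen [CC23] identified a collision operator in the dynamics near the Fermi ball, in a time window where it changes the momentum distribution by a vanishing amount.

The kinetic time scale has been reached for random Schrödinger operators [EY00] and for nonlinear waves [LS11, DH23]. For quantum fluids a program was formulated in [LS09], and damping at the kinetic time was recently exhibited for spinless lattice fermions in [MNST26]. The approach of [LS09] rests on $\ell^1$-clustering of the reference state. This holds at positive temperature [Sal09] and fails for the Fermi ball.

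Here we follow the excitations of the Fermi ball through their decay, for all kinetic times.

### 1.1 Fermi Gas in the Weak-Coupling Regime

We consider fermions with spin $s\in\{\uparrow,\downarrow\}$ on a torus of side $2\pi L$, with momenta in $\Lambda=L^{-1}\mathbb Z^3$. Opposite spins interact through a pair potential:
$$H=\sum_{k,s}|k|^2a^*_{k,s}a_{k,s}+\frac{\lambda}{L^3}\sum_{k,k',q}v(q)\,a^*_{k+q,\uparrow}a^*_{k'-q,\downarrow}a_{k',\downarrow}a_{k,\uparrow}.\tag{1.1}$$
Here $v\in C_c^\infty(\mathbb R^3)$ is real and radial. We take $L\to\infty$ with $L^2\in\mathbb N+\frac12$ and
$$\lambda=L^{-1+\varepsilon},\qquad 0<\varepsilon\le \tfrac1{100}.$$
Let $\Omega$ be the Slater determinant filling $B_{\rm F}=\{k\in\Lambda:|k|<1\}$ with both spins, and put $n_0=L^{-3}|B_{\rm F}|$.

### 1.2 Correlation Hamiltonian

For $\xi=(k,s)$ let $c_\xi=a_{k,s}$ if $|k|>1$ (a particle) and $c_\xi=a^*_{k,s}$ if $|k|<1$ (a hole). Put
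$$e(k)=\big||k|^2-1\big|\ge \tfrac12L^{-2},\qquad H_0=d\Gamma(e),\qquad \mathcal N=d\Gamma(1).$$
Here $d\Gamma$ and $\Gamma$ denote second quantization with respect to the $c_\xi$, whose vacuum is $\Omega$. Normal ordering gives
$$H=H_0+\lambda V+(1+\lambda v(0)n_0)(N_\uparrow+N_\downarrow)+\text{const},\qquad V=P+W+Q+W^*+P^*.\tag{1.2}$$
The operator $P$ creates four excitations, $Q$ scatters two, and $W$ turns one into three. We write $V'=W+Q+W^*$.

A parent with momentum $p$ decays through a *channel* $(q,r)$ into daughters with momenta
$$k_1=p-q,\qquad k_2=p-r,\qquad k_3=p-q-r.$$
Let $\chi_p(q,r)$ be the indicator that $k_1,k_2$ lie on the same side of the unit sphere as $p$, and $k_3$ on the other side. With $\bar s$ the spin opposite to $s$,
$$W=\sum_\xi C_\xi^*c_\xi,\qquad C^*_{(p,s)}=\pm L^{-3}\sum_{q,r}v(q)\chi_p\,c^*_{k_1,s}c^*_{k_2,\bar s}c^*_{k_3,\bar s}.$$
The energy transfer is $\omega=e(k_1)+e(k_2)+e(k_3)-e(p)$. It equals $-2q\cdot r$ for a particle and $2q\cdot r$ for a hole.

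Call a function of one or several momenta *regular* if it is uniformly continuous on bounded sets once the side of the unit sphere is fixed for each momentum. For regular $h=h(p,k_1,k_2,k_3)$ define
$$\gamma_h(p)=2\pi\int v(q)^2\,h\,\chi_p\,\delta(\omega)\,dq\,dr,\qquad \gamma=\gamma_1 .$$
The function $\gamma$ is the golden rule rate. For fixed $q$, the variable $r$ ranges over a unit ball, so $\gamma\le C\int v(q)^2|q|^{-1}dq$.

### 1.3 Correlated Fermi Ball

The vector $\Omega$ is far from stationary, since $\|\lambda P\Omega\|$ is of order $\lambda L^{3/2}\gg1$ when $v\ne0$. In Section 3 we construct an explicit unitary $T$, commuting with $N_\uparrow$ and $N_\downarrow$, that removes $P$. To first order it is the Rayleigh–Schrödinger correction. The correlated Fermi ball is $\Psi_0=T\Omega$.

### 1.4 Main Result: Lifetime and Kinetic Limit

For a regular function $g$ of one momentum with $0<\inf g$ and $g\le1$, let $g_\vartheta$ solve
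$$\partial_\vartheta g_\vartheta(p)=2\pi\int v(q)^2\chi_p\,\delta(\omega)\big[g_\vartheta(k_1)g_\vartheta(k_2)g_\vartheta(k_3)-g_\vartheta(p)\big]dq\,dr,\qquad g_0=g.\tag{1.3}$$
By Lemma 2.4 this is an ordinary differential equation on the bounded regular functions. Its solution stays between $e^{-\vartheta\sup\gamma}\inf g$ and $1$.

**Theorem 1.1 (Lifetime and kinetic limit).** *There is $E_0\in\mathbb R$ with $\|(H-E_0)\Psi_0\|\le\lambda^2L^{-1/20}$ for large $L$. Fix any $\vartheta>0$ and put $t=\vartheta\lambda^{-2}$. The errors $o(1)$ in (i) and (iii) vanish as $L\to\infty$, uniformly for momenta in a fixed bounded set.*

*(i) For $p\in\Lambda$ with $|p|>1$,*
$$\big\langle a^*_{p,s}\Psi_0,\,e^{-it(H-E_0)}a^*_{p,s}\Psi_0\big\rangle=e^{-it\left(|p|^2+\lambda v(0)n_0+\lambda^2\Delta(p)\right)}\,e^{-\vartheta\gamma(p)/2}+o(1),$$
*where $\Delta$ is the real function defined in (4.2).*

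*(ii) The rate obeys Landau's law:*
$$\lim_{|p|\downarrow1}\frac{\gamma(p)}{(|p|^2-1)^2}=\frac{\pi^3}{2}\int_0^2v(q)^2\,dq .$$

*(iii) Fix $n$, let $\xi_i=(p_i,s_i)$ be distinct, and put $\Psi(t)=e^{-itH}c^*_{\xi_1}\cdots c^*_{\xi_n}\Psi_0$. Then*
$$\langle\Psi(t),T\,\Gamma(g)\,T^*\Psi(t)\rangle=\prod_{i=1}^ng_\vartheta(p_i)+o(1).$$

**Remarks.**

1. By (i), the quasiparticle survives until time $t$ with probability $e^{-\lambda^2t\gamma(p)}+o(1)$. No smallness of $\vartheta$ is required.

2. Equation (1.3) is the backward equation of a branching process, in which each excitation splits into three at rate $\gamma$. Thus (iii) identifies the joint law of all the excitations. The mean of this process solves the Boltzmann–Nordheim equation linearized at the Fermi ball.

3. In the units of [BNPSS22], where $\hbar=1/L$, our potential has range $\hbar$ and strength $\hbar^{1-\varepsilon}$. This is not the mean-field scaling, and screening does not appear at leading order. The condition $\lambda\gg1/L$ says that the width $\lambda^2$ exceeds the level spacing $L^{-2}$ of $H_0$.

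4. As in [BNPSS22], the reference state is an explicit approximate eigenvector. We do not prove that it is the ground state, and we do not take $L\to\infty$ at fixed $\lambda$. Restricting the interaction to opposite spins keeps the Hartree–Fock dispersion exactly quadratic, which we use in Section 2.

5. The unitary $T$ is a dressing transformation in the sense of Faddeev [Fad63]. Its estimate uses the power counting for Fermi surfaces familiar from [FT90]. We never expand the dynamics beyond second order. Instead we use the sewing argument of rough path theory [Lyo98, Gub04], which was applied to a quantum Lorentz gas in [GS26].

**Organization of the paper.** Section 2 contains the counting estimates. In Section 3 we construct $T$. In Section 4 we estimate the first two terms of the Dyson series, and in Section 5 we show that they control a short kinetic time step. In Section 6 we prove that decay products do not recombine. Section 7 completes the proof.

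## 2 Counting Resonances: Key Estimates

Let $\mathcal F_K$ be the space of states with at most $K$ excitations, all with $|k|\le K$, and let $\|\cdot\|_K$ be the norm of an operator restricted to it. Throughout, $K_0\le K\le(\log L)^2$ for a large constant $K_0$, and $1\le\tau\le\vartheta\lambda^{-2}$. Positive constants $C,c$ may depend on $v,\varepsilon,\vartheta$, but not on $K,L,\tau$. We write

- $A\lesssim B$ if $A\le CK^CB$;
- $A\lessapprox B$ if $A\le C_\kappa L^\kappa B$ for every $\kappa>0$.

Put $w_\tau(\omega)=\min(\tau,1/|\omega|)$, and let $Y_\rho$ be the $\rho$-neighbourhood of a set $Y$. The symbol $\sum'$ stands for $L^{-6}\sum_{q,r\in\Lambda}$, restricted to $|q|,|r|\le CK$.

Let $X$ be a normal-ordered monomial with $j$ legs, whose kernel has norm $b$ as an operator from the annihilation legs to the creation legs. Then
$$\|X\Xi\|\le b\,\|(\mathcal N+j)^{j/2}\Xi\|.\tag{2.1}$$
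If all legs are of one kind, $b$ is the $\ell^2$ norm of the kernel.

**Lemma 2.1 (Shells and pairs).**

*(a) For $h\le C$ we have $\#\{k\in\Lambda:e(k)\le h\}\lessapprox L^3h$. If also $h\ge1/L$, the bound is $CL^3h$.*

*(b) Fix the types (particle or hole) and the total momentum of two excitations. Let $Y$ be the set of momenta $|k|\le CK$ of the first for which their total energy lies in a given interval of length $u\le1$. Then $|Y_\rho|\lesssim u+\rho$ for $\rho\le 1$. Consequently, uniformly in $E$,*
$$L^{-3}\sum_{k}w_\tau(\text{total energy}-E)\lesssim\log2\tau+\tau/L.\tag{2.2}$$

*Proof.* (a) An integer $n$ has $O(n^{1/2+\kappa})$ representations as a sum of three squares. For $h\ge 1/L$, compare with the volume.

(b) For equal types, the energy is $\pm2|k-k_*|^2$ plus a constant. For opposite types with total momentum $q$, the point $k$ lies within $|q|$ of the unit sphere and in a slab of width $u/|q|$. If $|q|\le\rho$, the first condition gives the claim. Otherwise $|Y_\rho|\lesssim|q|(u/|q|+\rho)$. Taking $\rho=C/L$ and summing over dyadic $u$ gives (2.2). ∎

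**Lemma 2.2 (Absence of revivals).** *There is $M=M(\varepsilon)$ with the following property. If $\varphi$ is supported in $|q|,|r|\le CK$, then*
$$\int_{|u|\le\vartheta\lambda^{-2}}\Big|{\sum}'\varphi\,e^{2iuq\cdot r}-\int\varphi\,e^{2iuq\cdot r}dq\,dr\Big|\,du\lesssim\|\varphi\|_{C^M}L^{-3\varepsilon}.$$

*Proof.* Let $\|\varphi\|_{C^M}=1$ and $t=\vartheta\lambda^{-2}$. By Poisson summation in $r$, the sum equals
$$L^{-3}\sum_{q\in\Lambda}\sum_{m\in\mathbb Z^3}\hat\varphi(q,2\pi Lm-2uq),\qquad|\hat\varphi(q,y)|\lesssim\langle y\rangle^{-M}.$$
The term $m=0$ is a Riemann sum for the integral. For $|u|\le L^{1/4}$ the error is $\lesssim\langle u\rangle/L$. For larger $|u|$, both sum and integral are $\lesssim|u|^{-3}+L^{-3}$. The total contribution is $\lesssim L^{-1/2}$.

For $m\ne0$ write $q=n/L$ and put $\kappa=\varepsilon/4$. For large $M$ we may discard the terms with $|2\pi Lm-2un/L|>L^\kappa$. The remaining terms satisfy
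$$|m|\lesssim t/L,\qquad |n|\ge|m|,\qquad|m\times n|\lesssim L^\kappa,$$
where the second inequality uses $t\ll L^2$. Each has $u$-integral $\lesssim L/|n|$.

For fixed $m$ and $m\times n$, the vectors $n$ lie in an arithmetic progression with step $m/\gcd(m)$. Hence $\sum_n|n|^{-1}\lesssim L^{3\kappa}\gcd(m)|m|^{-1}\log L$. Since $\sum_{0<|m|\le R}\gcd(m)/|m|\le CR^2$, the total is $\lesssim t^2L^{-4+3\kappa}\log L\lesssim L^{-3\varepsilon}$. ∎

Put $\rho_L=L^{-\varepsilon/M}$.

**Lemma 2.3 (Density of channels).** *Uniformly in $E$ and $|p|\le CK$, we have $\sum'1(|2q\cdot r-E|\le1/\tau)\lesssim1/\tau$. Hence*
$${\sum}'w_\tau(\omega)\lesssim\log2\tau,\qquad{\sum}'w_\tau(\omega)^2\lesssim\tau,\qquad{\sum}'|\hat f(\omega)|^2\lesssim\|f\|_2^2\tag{2.3}$$
*for $f$ supported in an interval of length $\tau$. If one daughter is required to lie in a set $Y$, the first two bounds in (2.3) gain the factor $|Y_\rho|^{1/2}+L^{-\varepsilon}$, for any $\rho\in[\rho_L,1]$.*

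*Proof.* For fixed $k_1$ the function $2q\cdot r$ is linear in $r$, with gradient of length $2|p-k_1|$. The same holds for $k_2$. For fixed $k_3$ it is a definite quadratic function. So under the measure $1(k_i\in Y)\,dq\,dr$ it has density
$$\lesssim\int_{Y\cap\{|k|\le CK\}}(1+|p-k|^{-1})\,dk\lesssim|Y|^{1/2}.\tag{2.4}$$
Dominate the restrictions on $q,r$ by a smooth $\varphi$ with $\|\varphi\|_{C^M}\le C\rho^{-M}$. Dominate the energy window by a function with Fourier support in $[-\tau,\tau]$. Then Lemma 2.2 and (2.4) give the counting bound.

Dyadic summation gives the first two estimates in (2.3). The third follows from Sobolev's inequality on intervals of length $1/\tau$ and Plancherel's theorem. ∎

Let $\nu_{p,h}$ be the density of $\omega$ under $v(q)^2h\chi_p\,dq\,dr$, so that $\gamma_h(p)=2\pi\nu_{p,h}(0)$. Put
$$\sigma(p)=\pi\nu_{p,1}(0)-i\,{\rm p.v.}\!\int\nu_{p,1}(E)\,\frac{dE}{E}.$$

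**Lemma 2.4 (Golden rule).** *The functions $\gamma_h$ and $\sigma$ are regular, and $|\sigma(p)|\lesssim1$ for $|p|\le CK$. For such $p$ and $\tau\ge L^{1/10}$,*
$$\Big|{\sum}'v^2\chi_p\int_0^\tau(\tau-u)e^{-iu\omega}du-\tau\sigma(p)\Big|\lesssim\tau L^{-c}.\tag{2.5}$$
*If $I,J$ are $\lambda^{-2}$ times fixed subintervals of $[0,\vartheta]$ and $K$ is fixed, then uniformly in $p$*
$$\lambda^2{\sum}'v^2h\chi_p\int_I\!\int_Je^{-i(u-u')\omega}du'du=\lambda^2|I\cap J|\,\gamma_h(p)+o(1).\tag{2.6}$$

*Proof.* First let $h$ be smooth. Replace the sharp cutoffs in $\chi_p$ by cutoffs that are smooth on scale $\rho$. The smooth part has a density with $C^1$ norm $\lesssim\rho^{-M}$, because $\int\varphi\,e^{2iuq\cdot r}=O(|u|^{-3})$. The remaining boundary layer has density $\lesssim\rho^{1/2}$ by (2.4).

Optimizing in $\rho$ shows that $\nu_{p,h}(E)$ is Hölder continuous in $E$, with norm $\lesssim1$, and regular in $p$. This gives the first assertions, and also (2.5) and (2.6) with integrals in place of sums.

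Both sums contain a function $\hat f(\omega)$ with $|f|\le C\tau$ and $|\hat f|\le C\tau w_\tau$, where $\tau=\vartheta\lambda^{-2}$ in (2.6). Take $\rho=\rho_L$. Lemma 2.2 replaces the smooth part by its integral, and Lemma 2.3 bounds the boundary layer. Both errors are $\lesssim\tau L^{-c}$.

For regular $h$, approximate uniformly and use (2.4) and $\sum'w_\tau^2\lesssim\tau$. ∎

**Lemma 2.5 (Averaging).** *Consider a momentum-conserving kernel with $j\ge4$ legs, including at least one creation and one annihilation leg, and with all momenta at most $CK$. Suppose it is bounded by $L^{3-3j/2}w_\tau(\omega)$, where $\omega$ is its total energy transfer. Then its norm is $\lesssim\tau^{1/2}(\log2\tau+\tau/L)^{1/2}$.*

*Proof.* Apply Schur's test. One side has at least two legs, and we use (2.2) for two of them. On the other side we use $w_\tau\le\tau$. ∎

## 3 Removal of the Vacuum Terms

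For a pure creation operator $G$, let $G/E$ be the operator whose kernel is divided by the total energy $E$ of the legs. If $S=-G/E+(G/E)^*$, then $[H_0,S]=-G-G^*$.

We set $T=e^{S_0}e^{S_1}\cdots e^{S_{15}}$ with $S_i=G_i-G_i^*$, where the $G_i$ are defined as follows. Let
$$\rho_0=L^{-4\varepsilon},\qquad\eta=\lambda^{7/4}.$$
Let $\zeta(e)$ be a smooth step on scale $\rho_0$, equal to $0$ for $e\le\rho_0$ and to $1$ for $e\ge2\rho_0$.

- $G_0$ is $-\lambda P/E$ with a factor $\zeta(e(k))$ on each leg.
- $G_1=-\lambda P/E-G_0$.
- For $2\le n\le15$, expand the conjugation of $H_0+\lambda V$ by $e^{S_0}\cdots e^{S_{n-1}}$ in commutators, and normal order. Let $P_n$ be the pure creation part with $n$ vertices. Then $G_n=-1(E\ge\eta)P_n/E$.

Write $X(u)=e^{iuH_0}Xe^{-iuH_0}$.

**Lemma 3.1 (Dressed Hamiltonian).** *On $\mathcal F_K$,*
$$\tilde H:=T^*(H_0+\lambda V)T=\tilde E+H_0+\lambda V'+\lambda^2d\Gamma(z_L)+Z+\mathcal R,$$
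*where $\tilde E\in\mathbb R$ and the following hold.*

*(a) $\|\mathcal R\|_K\lessapprox\lambda^2L^{-1/10}$.*

*(b) $Z\Omega=0$, $Z\mathcal F_K\subset\mathcal F_{K+K_0}$, and $\|Z\|_K\lessapprox\lambda^2$. For $1\le|I|\le L$ we have $\|\int_IZ(u)du\|_K\lessapprox\lambda^2|I|^{1/2}$.*

*(c) $z_L$ converges uniformly to a bounded, real, regular function $z$.*

*(d) $\|c_\xi^*T-Tc_\xi^*\|_K\to0$.*

### 3.1 Power Counting

Every term of the commutator expansion is a finite sum of *diagrams*. A diagram of order $n$ is a connected graph with $n$ four-valent vertices, no self-loops, and $j$ normal-ordered external legs. Its lines carry momenta in $\Lambda$, which are conserved at each vertex and summed. Diagrams with $j=0$ are constants.

A *vacuum diagram* has $j>0$ legs, all of one kind. It has $j\ge4$, because a particle and a hole cannot occupy the same momentum.

When a generator is contracted into a larger diagram, its vertices form a *cluster* $\mathcal C$. Its denominator becomes the total energy $E_{\mathcal C}$ of the lines leaving $\mathcal C$. The summand of a diagram is therefore bounded by $C(\lambda L^{-3})^n\prod_{\mathcal C}E_{\mathcal C}^{-1}$. The following properties hold by induction.

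- Clusters are connected, are nested or disjoint, and have at least four legs.
- Each cluster has a vertex, its *root*, that lies in no smaller cluster.
- Each diagram in the Hamiltonian has a vertex, its root, that lies in no cluster.
- $E_{\mathcal C}\ge\eta$ unless $\mathcal C$ is a single vertex.
- Generators and vacuum diagrams contain only momenta bounded by a constant. On states with momenta at most $K$, every diagram contains only momenta at most $K+C$.

**Lemma 3.2 (Power counting).** *Consider a diagram of order $n\ge2$ in the Hamiltonian, with $j\ge2$ legs and all momenta at most $CK$.*

*(a) Divide the legs into two nonempty sets. As an operator from one set to the other, the kernel has norm $\lessapprox\lambda^n\eta^{-m}$, for an integer $m\ge 0$ with $2m\le n-2$ and $j\le2(n-2m)+2$. In particular the norm is $\lessapprox\lambda^{2+(n-2)/8}$.*

*(b) For a vacuum diagram and $\eta\le h\le C$, the part of the kernel with $E\le h$ has $\ell^2$ norm $\lessapprox h\,\lambda^{2+(n-2)/8}L^{3/2}$.*

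*Proof.* Restrict each $E_{\mathcal C}$ to a dyadic scale. There are $\lessapprox1$ choices. For a dyadic threshold $u\le1$, call a cluster *soft* if its scale is at most $u$. Call a line or external leg soft if it leaves a soft cluster; it then has energy at most $Cu$. Let $N(u)$ be the number of soft clusters.

Cutting the soft lines breaks the graph into connected *blocks*. The root of a soft cluster lies in a block all of whose legs are soft, and different soft clusters give different blocks. Let $m(u)$ be the number of these blocks with only two legs. The other $N(u)-m(u)$ have at least four.

Call the two sets of external legs *in* and *out*. Let $d_{\rm in}(u)$ be the number of independent momenta among the soft lines and legs when the in-legs are fixed, and define $d_{\rm out}(u)$ in the same way.

To compute $d_{\rm in}$, collapse each block to a point. Then merge into one point the free ends of the soft out-legs and all blocks carrying a non-soft out-leg. Counting cycles in the resulting connected graph gives
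$$d_{\rm in}=\#\{\text{soft internal lines}\}+\#\{\text{soft out-legs}\}-\#\{\text{blocks with no non-soft out-leg}\}.$$
Adding the analogous formula for $d_{\rm out}$, we obtain
$$d_{\rm in}+d_{\rm out}=\sum_B(\deg B-o_B).$$
Here $\deg B$ counts the soft legs of the block $B$. The number $o_B\in\{0,1,2\}$ counts the kinds (in, out) of which $B$ has no non-soft external leg.

Suppose $N(u)>0$. Then $\deg B\ge1$, and $o_B=2$ forces $\deg B$ to be even. So every term is nonnegative. A block with at least four legs, all soft, contributes at least $2$. Therefore
$$d_{\rm in}(u)+d_{\rm out}(u)\ge2\big(N(u)-m(u)\big).\tag{3.1}$$

Now apply Schur's test. In each of the two sums, choose independent momenta greedily, in order of increasing scale. They determine all other momenta, and $d_{\rm in}(u)$, respectively $d_{\rm out}(u)$, of them are soft at threshold $u$. By Lemma 2.1(a), a momentum of scale $u$ takes $\lessapprox L^3u$ values. The powers of $L^3$ cancel, because there are $n+1-j/2$ loops. By (3.1), the norm is
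$$\lessapprox\lambda^n\prod_u2^{N(u)-(d_{\rm in}(u)+d_{\rm out}(u))/2}\le\lambda^n\prod_u2^{m(u)}.\tag{3.2}$$

Below the scale $\eta$, all soft clusters are single vertices, and $m(u)=0$. Suppose $m(u)>0$. Each two-leg block has at least two vertices. A minimal soft cluster is a further block, and the root of the diagram lies in yet another. Thus $2m(u)\le n-2$.

Replacing the two-leg blocks by lines leaves a connected graph with at most $n-2m(u)$ vertices, so $j\le2(n-2m(u))+2$. This proves (a), with $m$ the largest value of $m(u)$ that occurs.

For (b), regard the whole diagram as one more cluster, of scale $h$ and with factor $1/h$. At thresholds $u\ge h$ its root may lie in a two-leg block, so there we only have $2m(u)\le n-1$. Take a single in-leg. By (3.2) the norm is $\lessapprox\lambda^n\eta^{-(n-2)/2}h^{-1/2}$. The in-leg takes $\lessapprox L^3h$ values, so the $\ell^2$ norm is larger by at most the square root of this number. Multiplying by $h$ gives (b). ∎

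### 3.2 Number of Excitations

**Lemma 3.3 (Stability of the number operator).** *Let $\Xi\in\mathcal F_K$ be normalized, $0\le u\le1$, and $\Xi_i=e^{uS_i}e^{S_{i+1}}\cdots e^{S_{15}}\Xi$. For every $\ell$,*
$$\|\mathcal N^\ell\Xi_i\|\lessapprox N_i^\ell,\qquad N_0=\lambda^2L^3,\quad N_1=\lambda^2L^3\rho_0,\quad N_i=1\ \ (i\ge2).$$
*Moreover $\|S_i\Xi_i\|\lessapprox\lambda^2L^{3/2}$ for $i\ge2$, and $\|[S_i,c_\xi^*]\Phi\|\lessapprox\lambda\|\mathcal N^{1/2}\Phi\|$ for $i=0,1$ and all $\Phi$.*

*Proof.* For $i\ge2$, Lemma 3.2(b) and dyadic summation show that the kernel of $G_i$ has $\ell^2$ norm $\lessapprox\lambda^2L^{3/2}\le L^{-2/5}$. Expand $e^{uS_i}$ to a high finite order and use (2.1). On the remainder use $\mathcal N\lesssim L^3$, which holds because all momenta are at most $K$. Descending induction on $i$ gives the claims for $i\ge2$.

For $i=0,1$ write $1/E=\int_0^\infty e^{-yE}dy$. Also write $1-\prod\zeta$ as a sum of four products, each containing a factor $1-\zeta$. Then $G_i^*$ is a sum of terms
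$$\lambda\int_0^\infty dy\iint\check v(x-x')\,b_1(x)b_2(x)b_3(x')b_4(x')\,dx\,dx',$$
with $\|\check v\|_{L^1}\le C$. Each $b_l(x)$ is a field $L^{-3/2}\sum_ke^{\pm ikx}e^{-ye(k)}c_k$ with cutoffs. It satisfies $\int\|b_l(x)\Phi\|^2dx\le C\|\mathcal N^{1/2}\Phi\|^2$, and by Lemma 2.1(a)
$$\|b_l(x)\|^2\lessapprox\langle y\rangle^{-1}e^{-y/(2L^2)}.$$
For $i=1$, one of the four fields also satisfies $\|b_l(x)\|^2\lessapprox\rho_0$.

Bound three fields, including this one, in operator norm, and the fourth by the Cauchy–Schwarz inequality. This gives
$$\|G_i^*\Phi\|\lessapprox N_i^{1/2}\|\mathcal N^{1/2}\Phi\|.$$
In the commutator with $c^*_\xi$, one field is replaced by a number of size at most $L^{-3/2}$, and the same argument gives the stated bound. Finally, Grönwall's lemma for the expectation of $(\mathcal N+L^\kappa N_i)^{2\ell}$ gives the moment bounds. ∎

### 3.3 Proof of Lemma 3.1

All $S_i$ preserve the condition that every momentum is at most $K$. We may therefore insert into $V$ smooth cutoffs at momentum $CK$. Expand each conjugation by Taylor's formula to a large order $k=k(\varepsilon)$, and collect the constants in $\tilde E$.

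**Taylor remainders.** The kernel of $S_0$ vanishes near the Fermi surface. In terms of the original operators $a,a^*$, it is a smooth compactly supported function with $C^{10}$ norm at most $C\lambda\rho_0^{-11}$.

Hence $S_0$ and $[H_0,S_0]$ are integrals, over the torus and over three relative positions, of quartic monomials in fields $a^\#(f(\cdot-x))$. Here $f$ is a fixed Schwartz function, periodized, and the weight of the relative positions has $L^1$ norm at most $C\lambda\rho_0^{-11}$. The cut-off interaction is an integral of quartic and quadratic monomials of the same kind, with constants $\lesssim1$.

These fields are bounded and their anticommutators are integrable. By the Leibniz rule, the $k$-fold commutators with $S_0$ have norm $\lesssim L^3(\lambda\rho_0^{-11})^k\le L^{3-k/2}$.

For $i\ge1$, the remainder consists of diagrams of order $n\ge k$ acting on $\Xi_i$. By (2.1) and Lemmas 3.2 and 3.3, each has norm
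$$\lessapprox L^{3/2}N_1(\lambda N_1)^{n-2m}(\lambda^2/\eta)^m.$$
Since $\lambda N_1=L^{-\varepsilon}$ and $\lambda^2/\eta=\lambda^{1/4}$, this is $\lessapprox L^{3-\varepsilon k}$. So all remainders are negligible for large $k$.

**Remaining diagrams.** The first-order vacuum terms have been removed exactly. Those of orders $2$ to $15$ are left only with $E<\eta$, so they have norm $\lessapprox\eta\lambda^2L^{3/2}$. Vacuum diagrams of order at least $16$ have norm $\lessapprox\lambda^{2+14/8}L^{3/2}$. All other diagrams of order at least $3$ have norm $\lessapprox\lambda^{2+1/8}$. We put these into $\mathcal R$, which proves (a).

The two-leg diagrams of order $2$ sum to $\lambda^2d\Gamma(z_L)$, where
$$z_L(p)={\sum}'\frac{v(q)^2\,\tilde\chi_p}{e(p)+e(k_1)+e(k_2)+e(k_3)}.$$
Here $\tilde\chi_p$ requires $k_3$ to lie on the side of $p$, and $k_1,k_2$ on the other side. The summand has bounded support and is at most $Ce(k_1)^{-1/2}e(k_2)^{-1/2}$. By Lemma 2.1(a) it is uniformly integrable, so the Riemann sums converge uniformly. This proves (c).

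Let $Z$ be the sum of the other non-vacuum diagrams of order $2$. Only its time integral remains to be estimated. Put $\tau=|I|$, so that the time integral multiplies the kernel by a factor bounded by $2w_\tau$.

If two lines are contracted, the loop sum of $1/e$ is $\lessapprox1$, and Lemma 2.5 applies.

If one line is contracted, we may assume, after taking adjoints, that the three external legs of the generator are creation legs. The kernel is then at most $C\lambda^2L^{-6}w_\tau/(e_1+e_2+e_3)$, where $e_l$ are their energies. Two of these legs can be summed freely, and the average of $(e_1+e_2)^{-2}$ is $\lessapprox1$. The other vertex has two external legs of the same kind. The average of $w_\tau^2$ over this pair is $\lessapprox\tau$ by (2.2). Schur's test, with these squares as weights, gives the bound $\lambda^2\tau^{1/2}$. This proves (b).

For (d), use
$$\|c^*_\xi e^{S}\Phi-e^Sc^*_\xi\Phi\|\le\int_0^1\|[c^*_\xi,S]e^{uS}\Phi\|\,du$$
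for $S_0$ and $S_1$, and the smallness of $S_i$ for $i\ge2$. By Lemma 3.3 the error is $\lessapprox\lambda^2L^{3/2}$. ∎

## 4 The Dyson Series to Second Order

For an interval $I$ of length $\tau$, define
$$D_1(I)=-i\lambda\int_IV'(u)\,du,\qquad A(I)=-i\lambda\int_IW(u)\,du,$$
$$D_2(I)=-\lambda^2\iint_{I^2,\,u>u'}V'(u)V'(u')\,du'du-i\lambda^2\tau\,d\Gamma(z_L).$$
Then
$$D_2=\tfrac12D_1^2-\frac{\lambda^2}2\iint_{u>u'}[V'(u),V'(u')]\,du'du-i\lambda^2\tau\,d\Gamma(z_L).\tag{4.1}$$
The commutator is a sum of contractions of two vertices. There are three kinds.

- The *self-energy*: $W^*$ absorbs all three daughters of $W$.
- *Exchange terms*: one vertex is $Q$, or $W^*$ absorbs one or two daughters of $W$.
- *Tree terms*: $W$ is contracted with $W$, or $W^*$ with $W^*$, or the parents of $W$ and $W^*$ are contracted.

**Lemma 4.1 (Exchange terms).** *Take the absolute value of the summand of an exchange term and multiply it by $w_\tau(\omega_1)w_\tau(\omega_2)$, where $\omega_1,\omega_2$ are the energy transfers at the two vertices. The resulting kernel has norm $\lesssim\tau(\tau^{-c}+L^{-c})$.*

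*Proof.* By (2.2) and Schur's test, the kernel of $Q$ weighted by $w_\tau$ has norm $\lesssim\log2\tau+\tau/L$. By (2.3), that of $W$ has norm $\lesssim\tau^{1/2}$. A contraction is a composition of kernels, and $\tau^{1/2}/L\le CL^{-\varepsilon}$. This settles the terms containing $Q$.

For the other terms we use Schur's test with $\rho=\max(\tau^{-1/2},\rho_L)$. Let $p$ be the parent annihilated by $W$, and $p'$ the parent created by $W^*$. Let $\omega_1,\omega_2$ be the transfers of their channels. A row sum, in which the annihilation legs are fixed, has the form $\sum'w_\tau(\omega_1)w_\tau(\omega_2)$ over the channels of $p$. A column sum has the same form over the channels of $p'$. Both are $\lesssim\tau\log2\tau$.

*Two daughters are absorbed.* Let $k$ be the surviving daughter, and $k'$ the third excitation absorbed by $W^*$. Then
$$\omega_1-\omega_2=e(k)+e(p')-e(p)-e(k').$$
Where $|\omega_1-\omega_2|\ge\rho$, we have $w_\tau(\omega_1)w_\tau(\omega_2)\le2\rho^{-1}(w_\tau(\omega_1)+w_\tau(\omega_2))$. Both terms sum to $\lesssim\rho^{-1}\log2\tau$. For the second term, note that with $k'$ fixed the sum is parametrized by the variables $(q,r)$ of the second vertex.

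Where $|\omega_1-\omega_2|<\rho$, Lemma 2.1(b) confines $k$ to a set with $|Y_\rho|\lesssim\rho$. By Lemma 2.3 this part of the row sum is $\lesssim\tau(\rho^{1/2}+L^{-\varepsilon})\log2\tau$.

*One daughter $k$ is absorbed.* On the part of the kernel where $|k-p'|\le\rho^{1/2}$, the column sum gains a factor $\rho^{1/2}+L^{-\varepsilon}$ by Lemma 2.3.

On the other part, consider a row. There $\omega_2$ is a function of $k$ alone. It is either a definite quadratic function, or a linear function with gradient of length $2|k-p'|>\rho^{1/2}$. So $Y=\{k:|\omega_2|\le\rho\}$ satisfies $|Y_\rho|\lesssim\rho^{1/2}$. The row sum is therefore $\lesssim\big(\rho^{-1}+\tau\rho^{1/4}+\tau L^{-\varepsilon}\big)\log2\tau$. ∎

For $F\in L^2(I^2)$, let $\mathcal M[F]$ be the sum of the tree terms in $-\frac{\lambda^2}2\iint F(u,u')[V'(u),V'(u')]$. Define
$$\Delta=z+\operatorname{Im}\sigma,\qquad\Sigma=\tfrac12\gamma+i\Delta.\tag{4.2}$$

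**Lemma 4.2 (First and second order).** *For $L^{1/10}\le\tau\le\vartheta\lambda^{-2}$,*
$$\|D_1\|_K\lesssim\lambda\tau^{1/2},\qquad\|D_2\|_K\lesssim\lambda^2\tau,\qquad\|\mathcal M[F]\|_K\lesssim\lambda^2\|F\|_2 .$$
*If $K$ and $\delta=\lambda^2\tau$ are fixed, then up to operators of norm $o(1)$ on $\mathcal F_K$,*
$$D_1=A-A^*,\qquad D_2=\tfrac12(A-A^*)^2+\mathcal M[1_{u>u'}]-i\delta\,d\Gamma(\Delta).\tag{4.3}$$

*Proof.* The statements about $D_1$ follow from the kernel bounds for $W$ and $Q$ in the previous proof.

In a tree term, fix the momentum of the first parent, or of the contracted parent. The squared Hilbert–Schmidt norm is at most $C\lambda^4\sum'\sum'|\hat F(\pm\omega_1,\pm\omega_2)|^2$. The last estimate in (2.3), applied twice, bounds this by $CK^C\lambda^4\|F\|_2^2$.

By (2.5), the self-energy in (4.1) equals $-i\lambda^2\tau\,d\Gamma(\operatorname{Im}\sigma)$, up to an error $\lesssim\lambda^2\tau L^{-c}$.

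For exchange terms, let $\omega_1,\omega_2$ now be the signed energy transfers, and put $y=\max(|\omega_1|,|\omega_2|)+1/\tau$. Performing first the time integral with the larger frequency shows that the double integral is at most
$$Cw_\tau(\omega_1)w_\tau(\omega_2)+Cw_\tau(\omega_1+\omega_2)/y.$$
Lemma 4.1 handles the first summand. Where $y\ge L^{-1/50}$, Lemma 2.5 bounds the second by $CK^C\tau L^{-c}$. Where $y<L^{-1/50}$, the second is at most
$$C\sum_{\tau'}\frac{\tau}{\tau'}\,w_{\tau'}(\omega_1)w_{\tau'}(\omega_2),$$
with $\tau'$ dyadic between $L^{1/50}$ and $\tau$. Lemma 4.1 applies to each term. So the exchange terms in (4.1) are $\lesssim\lambda^2\tau L^{-c}$. Together with Lemma 3.1(c), this proves the lemma. ∎

## 5 Norm Approximation over One Time Step

For $I=[u_1,u_2]$, let
$$U(I)=e^{iu_2H_0}e^{-i(u_2-u_1)(\tilde H-\tilde E)}e^{-iu_1H_0},\qquad\mathcal D(I)=1+D_1(I)+D_2(I).$$

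**Lemma 5.1 (Sewing).** *There is a constant $C_1$ such that, for fixed $K$ and fixed $\delta=\lambda^2|I|\le K^{-2C_1}$,*
$$\|U(I)-\mathcal D(I)\|_K\le K^{C_1}\delta^{3/2}+o(1).$$

*Proof.* Let $I'$ be the union of consecutive intervals $I_1,I_2$ of equal length. Then $D_1$ is additive, and
$$D_2(I')=D_2(I_1)+D_2(I_2)+D_1(I_2)D_1(I_1).$$
So $\mathcal D(I_2)\mathcal D(I_1)-\mathcal D(I')$ contains only the products $D_1D_2$, $D_2D_1$ and $D_2D_2$. Moreover
$$(U-\mathcal D)(I')=U(I_2)(U-\mathcal D)(I_1)+(U-\mathcal D)(I_2)\mathcal D(I_1)+\big[\mathcal D(I_2)\mathcal D(I_1)-\mathcal D(I')\big].$$
The operator $U(I_2)$ is unitary, and $\mathcal D(I_1)$ maps $\mathcal F_K$ into $\mathcal F_{K+K_0}$.

Put $\delta_j=2^{-j}\delta$ and $K^{(j)}=K+jK_0$. Let $x_j$ be $\delta_j^{-1}\|U-\mathcal D\|_{K^{(j)}}$ for an interval of length $\delta_j\lambda^{-2}$. This does not depend on the position of the interval. By Lemma 4.2,
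$$x_{j-1}\le(1+y_j)x_j+y_j,\qquad y_j=C\,(K^{(j)})^C\delta_j^{1/2},\qquad\sum_jy_j\le C'K^{C}\delta^{1/2}.$$

Iterate until the length $\tau$ lies in $[L^{1/10},2L^{1/10})$. At that step $K^{(j)}\le(\log L)^2$. Compare $U$ with $\mathcal D-i\int Z$ by Duhamel's formula, using $\|V'\|_K\lesssim1$ and Lemma 3.1. This gives
$$x_j\lessapprox\lambda\tau^2+L^{-1/10}+\tau^{-1/2},$$
which tends to zero. Hence $x_0\le C''K^C\delta^{1/2}+o(1)$. ∎

## 6 Absence of Recombination

In this section $K$ and $\delta$ are fixed, and $L\to\infty$. Put $I_m=\lambda^{-2}[m\delta,(m+1)\delta)$, and divide each $I_m$ into $\lceil1/\delta\rceil$ equal *cells*.

For regular $h$, let $A_h(J)$ be $A(J)$ with the factor $h$ inserted into the kernel, and write
$$A_h(J)=\sum_\xi C_{h,\xi}(J)^*c_\xi .$$
Let $\Xi_0=c^*_{\xi_1}\cdots c^*_{\xi_n}\Omega$. Call a vector *$m$-outgoing* if it is a fixed linear combination of vectors obtained from $\Xi_0$ by applying finitely many of the following operators:

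- $A(J)$, where $J$ is a cell that precedes $I_m$;
- $d\Gamma(f)$ or $\Gamma(f)$, where $f$ is regular;
- functions of $\mathcal N$.

**Lemma 6.1 (No return).** *Let $\Xi$ be $m$-outgoing, let $J\subset I_m$ be a cell, and let $h$ be regular. Then*
$$\sum_\xi\|C_{h,\xi}(J)\Xi\|^2\to0,\qquad A(I_m)^*A_h(I_m)\Xi=\delta\,d\Gamma(\gamma_h)\Xi+o(1).\tag{6.1}$$
*In particular $A(J)^*\Xi\to0$.*

*Proof.* The commutator $[C_{h,\xi}(J),A_{h'}(J')]$ consists of contractions of one, two or three daughters. Regard it as an operator from $\mathcal F_K$ to $\ell^2(\xi)\otimes\text{Fock space}$. By Lemma 4.1 the first two kinds have norm $o(1)$. By (2.6),
$$[C_{h,\xi}(J),A_{h'}(J')]=\lambda^2|J\cap J'|\,\gamma_{\bar hh'}(\xi)\,c_\xi+o(1).\tag{6.2}$$

We prove the first claim for all $h$ by induction on the number of operators applied. For $\Xi_0$ there are boundedly many terms, each with coefficient at most $C\lambda^{-1}L^{-3}$. By (6.2), $C_{h,\xi}(J)$ commutes with earlier emissions up to $o(1)$. Moving it past $d\Gamma(f)$ or $\Gamma(f)$ only produces other regular weights $h$. Moving it past a function of $\mathcal N$ shifts the argument by three.

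The second claim follows from the first and from (6.2) with $J=J'=I_m$. ∎

With $J_i$ the cells of $I_m$ in increasing order, define
$$B_m=\tfrac12A(I_m)^2+\tfrac12\sum_{i>j}[A(J_i),A(J_j)],\qquad\mathcal E_m=1+A(I_m)+B_m-\delta\,d\Gamma(\Sigma).$$
By Lemma 4.2, $\|A(I_m)\|_K\lesssim\delta^{1/2}$ and $\|B_m\|_K\lesssim\delta$.

**Lemma 6.2 (Emission step).** *After enlarging $C_1$, every $m$-outgoing $\Xi\in\mathcal F_K$ satisfies*
$$\|U(I_m)\Xi-\mathcal E_m\Xi\|\le K^{C_1}\delta^{3/2}\|\Xi\|+o(1).$$

*Proof.* Use Lemma 5.1 and (4.3). By Lemma 6.1,
$$(A-A^*)\Xi=A\Xi+o(1),\qquad(A-A^*)^2\Xi=A^2\Xi-\delta\,d\Gamma(\gamma)\Xi+o(1).$$
In $\mathcal M[1_{u>u'}]$, remove the diagonal squares $J_i\times J_i$. They have measure at most $\delta|I_m|^2$, so by Lemma 4.2 the error is $\lesssim\delta^{3/2}$.

What remains is $\frac12\sum_{i>j}[A(J_i),A(J_j)]$, together with terms of the forms
$$A(J)^*A(J')^*\qquad\text{and}\qquad\sum_\xi C_{1,\xi}(J)^*C_{1,\xi}(J').$$
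By Lemma 6.1, both of these forms tend to zero on $\Xi$. ∎

## 7 Proof of Theorem 1.1

Lemma 3.1 gives $\tilde H\Omega=\tilde E\Omega+\mathcal R\Omega$. With (1.2), this proves the first assertion. By Lemma 3.1(d), the initial state $c^*_{\xi_1}\cdots c^*_{\xi_n}\Psi_0$ differs from $T\Xi_0$ by $o(1)$. It therefore suffices to study $U([0,t])\Xi_0$.

**Norm approximation.** Fix a large $K$, and choose $\delta=\vartheta/m_*$ comparable to $K^{-4C_1}$, with $m_*$ an integer. Define
$$\Xi_{m+1}=1(\mathcal N\le K)\,\mathcal E_m\Xi_m .$$
Each $\Xi_m$ is $m$-outgoing. Each emission raises $\mathcal N$ by two and the largest momentum by at most a constant, so $\Xi_m\in\mathcal F_{CK}$. We enlarge $C_1$ to absorb this constant and those below.

Let $G=(\mathcal N+1)^\ell$, and expand $\langle\mathcal E_m\Xi_m,G\,\mathcal E_m\Xi_m\rangle$. The terms linear in $A(I_m)$ or $B_m$ alone are $o(1)$, since the adjoints of these operators vanish asymptotically on outgoing vectors. By (6.1), the terms of order $\delta$ add up to
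$$\delta\,\big\langle\Xi_m,\big[(\mathcal N+3)^\ell-(\mathcal N+1)^\ell\big]d\Gamma(\gamma)\,\Xi_m\big\rangle\le C_\ell\,\delta\,\langle\Xi_m,G\,\Xi_m\rangle .$$
Here $C_\ell$ is independent of $K$, because $\gamma$ is bounded. All other terms change $\mathcal N$ by a bounded amount, and are at most $C_\ell K^{C_1}\delta^{3/2}\langle\Xi_m,G\,\Xi_m\rangle$. Iterating, we obtain
$$\langle\mathcal E_m\Xi_m,(\mathcal N+1)^\ell\mathcal E_m\Xi_m\rangle\le C_{\ell,n}+o(1),\qquad m< m_*.$$

So each truncation removes a vector of norm at most $C_{\ell,n}K^{-\ell/2}+o(1)$. Lemma 6.2 and the unitarity of $U$ give
$$\limsup_{L\to\infty}\big\|U([0,t])\Xi_0-\Xi_{m_*}\big\|\le C_nK^{C_1}\delta^{1/2}+C_{\ell,n}\,\delta^{-1}K^{-\ell/2}.\tag{7.1}$$
For $\ell>8C_1$, the right-hand side tends to zero as $K\to\infty$.

**Proof of (i).** Take $n=1$. The operators $A$ and $B_m$ raise $\mathcal N$, so the one-excitation component of $\Xi_{m_*}$ is $(1-\delta\Sigma(p))^{m_*}\Xi_0$. As $K\to\infty$ the coefficient tends to $e^{-\vartheta\Sigma(p)}$. Now use (7.1), and restore the phases from $H_0$ and from (1.2).

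**Proof of (iii).** Write (1.3) as $\partial_\vartheta g_\vartheta=\mathcal K(g_\vartheta)$, and let $f=g_{\vartheta-(m+1)\delta}$. Then
$$\Gamma(f)A(I_m)=A_h(I_m)\Gamma(f),\qquad h=f(k_1)f(k_2)f(k_3)/f(p),$$
and $\gamma_h-\gamma=\mathcal K(f)/f$. Expanding as above, and omitting errors that are $\lesssim\delta^{3/2}$ or $o(1)$, we find
$$\langle\mathcal E_m\Xi_m,\Gamma(f)\mathcal E_m\Xi_m\rangle=\big\langle\Xi_m,\big[1+\delta\,d\Gamma(\mathcal K(f)/f)\big]\Gamma(f)\Xi_m\big\rangle=\langle\Xi_m,\Gamma(g_{\vartheta-m\delta})\Xi_m\rangle .$$
Summing over $m$, the errors and truncations vanish as $L\to\infty$ and then $K\to\infty$. Hence $\langle\Xi_{m_*},\Gamma(g)\Xi_{m_*}\rangle$ differs from
$$\langle\Xi_0,\Gamma(g_\vartheta)\Xi_0\rangle=\prod_ig_\vartheta(p_i)$$
by a vanishing amount. The operator $\Gamma(g)$ has norm at most one and commutes with $H_0$, so (7.1) gives (iii).

**Proof of (ii).** Put $E=|p|^2-1$, and let $y=|p|^2-|p-q|^2$ be the energy given to the pair. The Pauli constraints require $0<y<E$.

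For fixed $q$, the hole momentum $k$ lies in the plane $2k\cdot q+|q|^2=y$ and satisfies $1-y<|k|^2<1$. Integrating over $k$ gives
$$\frac{\pi\min(y,b)}{2|q|},\qquad b=\Big(1-\frac{(y-|q|^2)^2}{4|q|^2}\Big)_+ .$$
Changing variables from $q$ to $(|q|,y)$, we obtain
$$\gamma(p)=\frac{\pi^3}{|p|}\int_0^\infty dq\,v(q)^2\int_0^Edy\,\min(y,b)\,1\big(y\le2|p|q-q^2\big).$$
The inner integral is at most $E^2/2$. For small $E$ it equals $E^2/2$ if $0<q<2$, and it vanishes if $q>2$. Dominated convergence gives (ii). ∎
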